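\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\cdim}{codim}

\title{The growth of off-diagonal Ramsey numbers\\ for vector spaces over $\F_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R_{\F_2}(s,d)$ be the least $n$ such that every red-blue coloring of the nonzero vectors of $\F_2^n$ has a blue subspace of dimension $s$ or a red subspace of dimension $d$. Hunter and Pohoata conjectured that $R_{\F_2}(2,d)$ is linear in $d$, and that $R_{\F_2}(s,d)$ is polynomial in $d$ for every fixed $s$. We settle both conjectures. The first is false: $R_{\F_2}(2,d)\gg d^{3/2}/\log^3 d$. The second is true, and the exponent has to grow with $s$: we have $c_sd^{s-1}\le R_{\F_2}(s,d)\le d^{C_s}$.

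The counterexample is a random linear preimage of a union of products of Hamming balls. The upper bound comes from a version of the Kelley--Meka theorem for functions of several variables, which needs no inverse theorem for the Gowers norms.
\end{abstract}

\section{Introduction}

Color the nonzero vectors of $\F_2^n$ red and blue, and call a subspace red (or blue) if all its nonzero vectors are. The Ramsey number $R_{\F_2}(s,d)$ is the least $n$ for which every such coloring has a blue $s$-dimensional subspace or a red $d$-dimensional subspace. It exists by the theorem of Graham, Leeb and Rothschild \cite{GLR}. The general upper bounds of Frederickson and Yepremyan \cite{FY}, and the recent multicolor bounds of Bishnoi and Kucheriya \cite{BK}, are of tower type.

The case $s=2$, in which the blue set is sum-free, is the analogue of the graph Ramsey number $R(3,m)$. It also arises in matroid theory. Nelson and Nomoto \cite{NN} proved that, for every even-plane matroid $N$, the $N$-free, claw-free binary matroids are $\chi$-bounded by the function $R_{\F_2}(2,d+1)+d(\dim N+4)$. After exponential bounds in \cite{NN,FY}, Hunter and Pohoata \cite{HP} used the work of Kelley and Meka \cite{KM} to prove that $R_{\F_2}(2,d)=O(d^7)$. The best lower bound they could give was $(2-o(1))d$.

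The paper \cite{HP} ends with two conjectures. Conjecture~1 states that $R_{\F_2}(2,d)=\Theta(d)$, and Conjecture~2 states that $R_{\F_2}(s,d)$ is polynomial in $d$ for every fixed $s$. In this paper we resolve both. Our first result shows that Conjecture~1 fails by a power of $d$.

\begin{theorem}\label{lower}
There is an absolute constant $c>0$ such that, for every $d\ge2$,
\[R_{\F_2}(2,d)\ge \frac{c\,d^{3/2}}{\log^3 d}.\]
\end{theorem}

Thus some sum-free subset of $\F_2^n$ meets every subspace of dimension $n^{2/3+o(1)}$. The complement of a sum-free set is a claw-free matroid, and it is $N$-free whenever the complement of $N$ contains a triangle. For all such $N$, therefore, no linear function can replace the one in the theorem of Nelson and Nomoto.

Our second result proves Conjecture~2. We are not aware of an earlier subexponential bound for any $s\ge3$.

\begin{theorem}\label{upper}
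For every $s\ge2$ there is a constant $C_s$ such that $R_{\F_2}(s,d)\le d^{C_s}$ for every $d\ge2$.
\end{theorem}

The possibility that $R_{\F_2}(s,d)=O_s(d)$ for all $s$ is also raised in \cite{HP}. A simple construction with random polynomials shows that, on the contrary, the exponent tends to infinity with $s$.

\begin{theorem}\label{polys}
For every $s\ge2$ there is a constant $c_s>0$ such that $R_{\F_2}(s,d)\ge c_sd^{s-1}$ for every $d\ge2$.
\end{theorem}

We prove Theorem~\ref{lower} in Section~\ref{sec:lower}. In Section~\ref{sec:overview} we reduce Theorem~\ref{upper} to a statement about functions of several variables, which is proved in Section~\ref{sec:flat}. Theorem~\ref{polys} is proved in Section~\ref{sec:polys}. The only substantial result that we quote is the almost-periodicity theorem, Lemma~\ref{AP}.

\bigskip

{\bf Notational conventions}. Vector spaces are finite and over $\F_2$, and logarithms are in base $2$. We write $|x|$ for Hamming weight, $\spn{N}$ for the span of a tuple $N$ of vectors, and $f\gg g$ for $g=O(f)$. For a set $A$ in a vector space $\Gamma$ we put $\mu(A)=|A|/|\Gamma|$ and $\mu_A=1_A/\mu(A)$. Inner products and $L^p$ norms refer to the uniform probability measure, and $f\circ g(x)=\E_y f(x+y)g(y)$. A function $f$ is \emph{positive definite} if all its Fourier coefficients $\widehat f(\xi)=\E_xf(x)(-1)^{\xi\cdot x}$ are nonnegative. Sums and products of positive definite functions are positive definite.

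\section{Proof of Theorem~\ref{lower}}\label{sec:lower}

We need a sum-free set $S\subset\F_2^n$ that meets every $d$-dimensional subspace. We first define a sum-free set in a larger space, and then pull it back by a random linear map.

Let $r,m$ be positive integers, put $k=256r^2$, and write the elements of $\Gamma=(\F_2^k)^m$ as $x=(x_1,\dots,x_m)$. Let $T$ be the set of $x\in\Gamma$ that have an index $i$ with
\[|x_i|\ge k-r\qquad\text{and}\qquad |x_j|<k/2-r\quad\text{for all }j\ne i.\]
We call $i$ the \emph{heavy index} of $x$. Within one block, this pair of Hamming balls is the niveau set construction of K\v r\'\i\v z \cite{Kriz} and Ruzsa \cite{Ruzsa}; see also \cite{Green,GN}. Products of Hamming balls were recently used by Hosseini, Kelley and Lovett \cite{HKL} as a barrier to almost-periodicity.

\begin{obs}\label{sumfree}
There are no $x,y,z\in T$ with $x+y+z=0$.
\end{obs}

\begin{proof}
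If all three have the same heavy index $i$, then $|x_i+y_i+z_i|\ge k-3r>0$. Otherwise one of them, say $x$, has a heavy index $i$ that is shared by neither of the others. Then $|y_i+z_i|<k-2r<|x_i|$.
\end{proof}

\begin{lemma}\label{exchange}
If $U\le\Gamma$ has codimension less than $mr$, then there are $t\in U$ and $i$ such that $|t_i|\ge k-r$ and $|t_j|\le r$ for all $j\ne i$.
\end{lemma}

\begin{proof}
Take a maximal set $B$ of standard basis vectors that is linearly independent modulo $U$ and has at most $r$ members in each block. As $|B|<mr$, some block $i$ has fewer than $r$ members of $B$. By maximality, all standard basis vectors of this block lie in $U+\spn B$, and hence so does their sum. Adding a suitable element of $\spn B$ to this sum gives $t$.
\end{proof}

Lemma~\ref{exchange} concerns subspaces of small codimension, whereas we must handle subspaces of small dimension. The link will be a positive definite function with few frequencies, whose positivity forces all blocks to be light at once. We build it from Newman's rational approximation \cite{Newman}, which was used by Beigel, Reingold and Spielman \cite{BRS} to intersect halfspaces. The way in which the blocks are combined follows the geometric lemma of Balister et al.\ \cite{BBC}; see also its refinements by Narang and Tang \cite{NT} and by Yang and Mao \cite{YM}.

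\begin{lemma}\label{certificate}
There are a set $\Omega\subset\Gamma$ with $\log|\Omega|\le k+O(m\log^2k\log 2m)$ and positive definite functions $F_1,\dots,F_m$ on $\Gamma$ such that, for each $i$:
\begin{itemize}
\item $\widehat{F_i}$ is supported on $\Omega$, and $\widehat{F_i}(0)>0$;
\item if $F_i(y)>0$, then $y_i=0$ and $|y_j|<k/2-2r$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\F_2^k$, the function $g(v)=(k-2|v|)/\sqrt k$ is positive definite and has $\E g^2=1$. So $g^2-1$ is positive definite, and therefore so is
\[h=2(g^3+g^2+g-1).\]
If $|v|\ge k/2-2r$ then $g(v)\le1/4$, and so $h(v)\le-1$ because $z^3+z^2+z$ is increasing. Choose integers $\ell=O(\log k)$ and $a=O(\log 2m)$ with $|h|\le2^\ell$ and $9^a\ge m+1$, and set
\[p(z)=\prod_{l=0}^{\ell}(1+2^{-l}z)^{2a}.\]
This polynomial has nonnegative coefficients and is nonnegative on $\mathbb R$. For $1\le z\le2^\ell$, each ratio $|1-2^{-l}z|/(1+2^{-l}z)$ is at most $1$, and it is at most $1/3$ when $1\le2^{-l}z\le2$. Hence
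\begin{equation}\label{newman}
(m+1)\,p(-z)\le p(z)\qquad(1\le z\le2^\ell).
\end{equation}
Writing $h_j=h(y_j)$, define
\[F(y)=\prod_{j}p(h_j)+\sum_{j}\big(p(h_j)-p(-h_j)\big)\prod_{j'\ne j}p(h_{j'}).\]
This is a polynomial in $h_1,\dots,h_m$ with nonnegative coefficients and constant term $1$. So $F$ is positive definite and $\widehat F(0)\ge1$. If $h_j\le-1$ for some $j$, then \eqref{newman} gives
\[F(y)\le\big((m+1)p(h_j)-p(-h_j)\big)\prod_{j'\ne j}p(h_{j'})\le0.\]
Let $F_i$ be the product of $F$ with the indicator of the subspace $\{y_i=0\}$. It is positive definite, and $\widehat{F_i}(0)\ge2^{-k}$. Its frequencies have weight at most $\Delta=6a(\ell+1)$ in every block other than the $i$th. So we may take $|\Omega|\le m2^k(k+1)^{\Delta m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
We may assume that $d$ is large. Take $r=\lfloor\sqrt d/32\rfloor$, so that $k\le d/4$. Take $m=\lfloor c'd/\log^3d\rfloor$, where the constant $c'>0$ is small enough that $|\Omega|\le2^{d/2}$. Put $n=\lfloor(mr-1)/2\rfloor\gg d^{3/2}/\log^3d$.

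Let $\Pi:\F_2^n\to\Gamma$ be a uniformly random linear map. For a $d$-dimensional subspace $V\le\F_2^n$, put $\Omega_V=\Omega\cap\Pi(V)^\perp$. Any given $2n+1$ linearly independent elements of $\Omega$ all lie in $\Omega_V$ with probability $2^{-d(2n+1)}$. There are at most $2^{nd}$ choices of $V$, and
\[2^{nd}\,|\Omega|^{2n+1}\,2^{-d(2n+1)}\le2^{-d/2}<1.\]
So we can fix $\Pi$ such that $\dim\spn{\Omega_V}\le2n<mr$ for every $V$.

Color $S=\Pi^{-1}(T)$ blue and the other nonzero vectors red. We have $0\notin S$, and by Observation~\ref{sumfree} there is no blue $2$-dimensional subspace. Let $V$ be any $d$-dimensional subspace, and apply Lemma~\ref{exchange} to $U=\Omega_V^\perp$ to obtain $t$ and $i$. Then
\[\E_{x\in V}F_i(\Pi x+t)=\sum_{\xi\in\Omega_V}\widehat{F_i}(\xi)(-1)^{\xi\cdot t}=\sum_{\xi\in\Omega_V}\widehat{F_i}(\xi)\ge\widehat{F_i}(0)>0.\]
Hence there is $x\in V$ for which $y=\Pi x+t$ has $y_i=0$ and $|y_j|<k/2-2r$ for all $j$. The vector $\Pi x=y+t$ has weight at least $k-r$ in block $i$ and weight less than $k/2-r$ in every other block. Thus $x\in S$, and $V$ is not red. This shows that $R_{\F_2}(2,d)>n$.
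\end{proof}

\section{Proof overview for Theorem~\ref{upper}}\label{sec:overview}

For $s=2$, the argument of \cite{HP} finds a large subspace on which $1_S\circ1_S$ is positive, where $S$ is the blue set. For larger $s$, it is suggested there that one should count parallelepipeds with prescribed sides instead. We follow this suggestion, with the change that the sides range over a chain of subspaces rather than a single one. The induction requires a wider class of functions, which we now describe.

A function $g$ on a vector space is \emph{completely positive} if there are finitely many nonnegative functions $f_\omega$ with $g(x+y)=\sum_\omega f_\omega(x)f_\omega(y)$ for all $x,y$. Averaging shows that $g=\sum_\omega f_\omega\circ f_\omega$, and conversely $f\circ f$ is completely positive whenever $f\ge0$. So a completely positive function is nonnegative, is positive definite, and attains its maximum at $0$. The class is closed under nonnegative linear combinations, products, composition with linear maps, and the operation $g\mapsto g\circ\mu_A$ for a subspace $A$. We call a function of several variables \emph{separately completely positive}, or \emph{SCP}, if it is completely positive in each variable when the others are fixed.

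Our variables will be tuples of vectors. For a function $K$ on $G_1^{u_1}\times\dots\times G_k^{u_k}$ and subspaces $A_i\le G_i$, let
\[\Phi_K(A_1,\dots,A_k)\quad\text{be the average of $K$ over }A_1^{u_1}\times\dots\times A_k^{u_k}.\]
A vector or a tuple in an argument of $\Phi_K$ stands for its span. We also regard a tuple $N\in G^D$ as a linear map $\F_2^D\to G$.

\begin{obs}\label{basic}
Let $K$ be SCP.
\begin{itemize}
\item[(a)] Enlarging any $A_i$ does not increase $\Phi_K(A_1,\dots,A_k)$.
\item[(b)] If $K\le1$, then $\rho=1-\Phi_K$ is subadditive in each argument:
\[\rho(\dots,A+A',\dots)\le\rho(\dots,A,\dots)+\rho(\dots,A',\dots).\]
\item[(c)] For fixed $B_i\le\F_2^{D_i}$, the function $\Phi_K(N_1B_1,\dots,N_kB_k)$ is SCP in the variables $N_i\in G_i^{D_i}$.
\item[(d)] If $H_1,\dots,H_e$ are SCP on a common domain, then $\E\prod_l H_l\ge\prod_l\E H_l$.
\end{itemize}
\end{obs}

\begin{proof}
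The average of a function $g$ over a subspace $A$ is $\sum_{\xi\in A^\perp}\widehat g(\xi)=g(0)-\sum_{\xi\notin A^\perp}\widehat g(\xi)$, which gives (a) and (b). The function in (c) is the average of $K(N_1b_1,\dots,N_kb_k)$ over $b_i\in B_i^{u_i}$. In one variable, (d) follows by expanding in characters and keeping only the constant terms. The general case follows by averaging out one variable at a time.
\end{proof}

A \emph{flag} of length $k$ is a chain $\mathbf G$ of vector spaces $G_1\ge\dots\ge G_k\ge G_{k+1}=0$. Its \emph{width} is $\min_i\dim(G_i/G_{i+1})$. A \emph{subflag} is a flag $\mathbf V$ with $V_i\le G_i$ and $V_i\cap G_{i+1}=V_{i+1}$ for all $i$. A point $(y_1,\dots,y_k)\in\prod G_i^{u_i}$ is \emph{generic} if, for each $i$, the $u_i$ entries of $y_i$ are linearly independent modulo $G_{i+1}$. Generic points of a subflag are generic in the original flag. Our main technical result is the following.

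\begin{proposition}\label{flat}
For every $k\ge1$ there is an integer $C=C(k)$ such that the following holds for all integers $P\ge2$ and $1\le u_1,\dots,u_k\le P$. Let $\mathbf G$ be a flag of length $k$ and width at least $P^C$, and let $K$ be an SCP function on $\prod G_i^{u_i}$ with $0<\max K\le2^P\,\E K$. Then there are a subflag $\mathbf V$ of width $P$ and a number $\lambda\ge\frac12\E K$ such that
\[\lambda\le K\le3\lambda\qquad\text{at every generic point of }\mathbf V.\]
\end{proposition}

Let us indicate where the difficulty lies. A density increment argument makes $K$ nearly constant on a product of subspaces $U_i\le G_i$ of very different dimensions (Lemma~\ref{local}). But these subspaces need not be nested. Nesting them costs a power of the dimension, as one sees from $K=1+(-1)^T$ for a multilinear form $T$, and we cannot pay this price at every increment. So we pay it only once. We use induction on $k$ to reach a subflag on which the best possible outcome of all increments is known in advance. We then construct nested subspaces that achieve this outcome, and on these no further increment exists.

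\subsection{Proof of Theorem~\ref{upper} given Proposition~\ref{flat}}

Let $d\ge2$, and suppose that the blue set $S\subset\F_2^n\setminus\{0\}$ meets every $d$-dimensional subspace. Then $S$ has density at least $2^{-d}$ in every subspace $G$ of dimension at least $d$, since a given nonzero vector lies in at most a proportion $2^d/|G|$ of the $d$-dimensional subspaces of $G$.

We claim that for each $k$ there is an integer $\kappa_k$ such that every flag in $\F_2^n$ of length $k$ and width at least $d^{\kappa_k}$ has a generic point $(y_1,\dots,y_k)\in G_1\times\dots\times G_k$ with blue span. The case $k=s$ gives $R_{\F_2}(s,d)\le s\,d^{\kappa_s}$, and hence the theorem.

We can take $\kappa_1=1$. Let $k\ge2$, and let $\kappa_k$ be large. The set $A=S\cap(G_1\setminus G_2)$ has density at least $2^{-d-1}$ in $G_1$. Define
\[K(y_2,\dots,y_k)=\E_{x\in G_1}\prod_{I\subset\{2,\dots,k\}}1_A\Big(x+\sum_{i\in I}y_i\Big).\]
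In each variable this has the form $f\circ f$ with $f\ge0$, so $K$ is SCP. Also $K\le1$. By the Cauchy--Schwarz inequality its average over $G_1^{k-1}$ is at least $2^{-2^{k-1}(d+1)}$, and by Observation~\ref{basic}(a) the same bound holds over $G_2\times\dots\times G_k$. Apply Proposition~\ref{flat} to the flag $(G_2,\dots,G_k)$ with $P=\max\{2^{k-1}(d+1),d^{\kappa_{k-1}}\}$. We obtain a subflag of width $P$ at whose generic points $K$ is positive. By induction, one of these points $(y_2,\dots,y_k)$ has blue span. As $K(y_2,\dots,y_k)>0$, some coset $y_1+\spn{y_2,\dots,y_k}$ lies in $A$. Then $(y_1,\dots,y_k)$ is generic and has blue span. \qed

\section{Proof of Proposition~\ref{flat}}\label{sec:flat}

Throughout this section $k$ is fixed, and implied constants may depend on it. We use the scales
\[D_{k+1}=P^3,\qquad D_i=D_{i+1}^{20}\quad(1\le i\le k).\]

\subsection{Density increments}

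We need the following form of the almost-periodicity theorem of Croot and Sisask \cite{CS} and Sanders \cite{Sanders}; see \cite[Theorem~3.2]{SS} and \cite[Section~2]{BS}.

\begin{lemma}\label{AP}
Let $\eps>0$, and let $A,A',B$ be subsets of a vector space with $\mu(A),\mu(A')\ge\beta>0$. Then there is a subspace $W$ of codimension $O_\eps(\log^4(2/\beta))$ such that
\[|\langle\mu_A\circ\mu_{A'}\circ\mu_W,1_B\rangle-\langle\mu_A\circ\mu_{A'},1_B\rangle|\le\eps.\]
\end{lemma}

The next lemma is the sifting argument of Kelley and Meka \cite{KM}, adapted to completely positive functions.

\begin{lemma}\label{increment}
Let $0<\eps<1$, $\lambda\ge1$ and $1\le u\le p$. Suppose that $g$ is completely positive on $U^u$, that $g\le2^p$, and that $\P(g\ge\lambda)\ge2^{-p}$. Then there is $U'\le U$ of codimension $O_\eps(p^9)$ with $\Phi_g(U')\ge(1-\eps)\lambda$.
\end{lemma}

\begin{proof}
Put $\eta=\eps/8$ and $B=\{g<(1-\eta)\lambda\}$. Choose an integer $r=O_\eps(p)$ with $(1-\eta)^r2^p\le\eta$. As $g^r$ is completely positive, we can write $g^r/\E g^r=\E_\nu\,\nu\circ\nu$ for a random nonnegative function $\nu$ of mean $1$. Since $\E g^r\ge2^{-p}\lambda^r$, we have
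\[\E_\nu\|\nu\|_2^2=g(0)^r/\E g^r\le2^{pr+p},\qquad \E_\nu\langle\nu\circ\nu,1_B\rangle\le\eta.\]
Fix $\nu$ with $\|\nu\|_2^2\le3\cdot2^{pr+p}$ and $\langle\nu\circ\nu,1_B\rangle\le3\eta$.

The identity $\nu=\int_0^\infty1_{\{\nu>t\}}\,dt$ expresses $\nu$ as the expectation of $\mu_A$ for a random level set $A$. The level sets are nested, so $\P(\mu(A)<\beta)\le\sqrt\beta\,\|\nu\|_2$ by Cauchy--Schwarz. Take $\beta=1/(16\|\nu\|_2^2)$. Two independent copies of $A$ then both have density at least $\beta$ with probability at least $1/2$. Hence there are $A,A'$ of density at least $\beta$ with $\langle\mu_A\circ\mu_{A'},1_B\rangle\le6\eta$.

By Lemma~\ref{AP}, the set $B$ has density at most $7\eta$ on some coset of a subspace $W\le U^u$ of codimension $O_\eps(p^8)$. The average of $g$ on this coset is at least $(1-8\eta)\lambda$. As $g$ is positive definite, its average on any subspace of $W$ is at least as large. Finally, $W$ contains $(U')^u$ for some $U'\le U$ of codimension at most $u\cdim W$.
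\end{proof}

\begin{lemma}\label{local}
There is $\eps=\eps(k)>0$ such that the following holds for large $P$. Let $K\le2^P$ be SCP on $\prod_{i=1}^kU_i^{u_i}$, with mean $\lambda\ge1$, where $u_i\le P$ for all $i$ and $\dim U_i\le2D_i$ for $i\ge2$. Suppose that
\begin{equation}\label{stable}
\Phi_K(U_1',\dots,U_k')\le(1+\eps)\lambda\quad\text{whenever each $U_i'\le U_i$ has codimension at most }D_{i+1}^{19}.
\end{equation}
Then $\P(|K-\lambda|>\lambda/2)\le2^{-P^3}$.
\end{lemma}

\begin{proof}
Put $\tau=(1+2\eps)(1-\eps)^{-k}\lambda$. We first show that $\P(K\ge\tau)<2^{-P^6}$. Suppose not. We claim that for $i=k,k-1,\dots,0$ there are $U'_{i+1},\dots,U'_k$, of codimensions as in \eqref{stable}, with the following property: for a proportion $2^{-O_\eps(D_{i+1}^2)}$ of all $(y_1,\dots,y_i)$, the average of $K$ over $\prod_{l>i}(U_l')^{u_l}$ is at least $(1-\eps)^{k-i}\tau$.

For $i=k$ this is our assumption. Suppose that it holds for some $i\ge1$, with proportion at least $2^{-w}$, where $P\le w=O_\eps(D_{i+1}^2)$. For a proportion at least $2^{-w-1}$ of all $(y_1,\dots,y_{i-1})$, we can apply Lemma~\ref{increment} in the variable $y_i$ with $p=w+1$. Each application gives a subspace $U_i'$ of codimension $O_\eps(D_{i+1}^{18})$. If $i\ge2$ then $U_i$ has at most $2^{4D_i^2}$ subspaces, and we take the most popular one. If $i=1$ there is only one application. This proves the claim, whose case $i=0$ contradicts \eqref{stable}.

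Now let $p\in\{P^3,P^3+1\}$ be odd. For large $P$ we obtain
\[a:=\|(K-\lambda)_+\|_p\le\tau-\lambda+2^{P-P^6/p}=O(\eps)\lambda.\]
For the lower tail we use the unbalancing argument of \cite{KM}. Let $K_i$ be the average of $K$ over its first $i$ variables, so that $K_0=K$ and $K_k=\lambda$. By Jensen's inequality, $\|(K_i-\lambda)_+\|_p\le a$. The function $f=K_{i-1}-K_i$ is positive definite in $y_i$, so $\E f^p\ge0$. Therefore
\[\|f\|_p\le2\|f_+\|_p\le2a+2\|K_i-\lambda\|_p,\]
and so $\|K_{i-1}-\lambda\|_p\le2a+3\|K_i-\lambda\|_p$. It follows that $\|K-\lambda\|_p\le3^ka\le\lambda/4$ if $\eps$ is small. Markov's inequality finishes the proof.
\end{proof}

\subsection{Placing the same vectors in several arguments}

In the next lemma, one should think of ``$\rho(y_1,\dots,y_k)$ is small'' as the vanishing of a system of multilinear forms, for which we want a totally isotropic flag. The proof resembles Brauer's diagonalization of forms \cite{Brauer}.

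\begin{lemma}\label{isotropic}
For $k\ge2$ there is a constant $C'=C'(k)$ such that the following holds for all integers $J,D\ge2$ and all $0<\delta\le1/2$. Let $\mathbf G$ be a flag of length $k$ such that $(G_2,\dots,G_k)$ has width at least $(JD)^{C'}$. Let $L\le1$ be SCP on $\prod G_i^{u_i}$, and put $\rho=1-\Phi_L$. Suppose that for all vectors $y_2\in G_2,\dots,y_k\in G_k$ there is $W\le G_1$ with
\[\cdim W\le J,\qquad\rho(W,y_2,\dots,y_k)\le\delta.\]
Then for $2\le i\le k$ there are $D$-dimensional subspaces $F_i\le G_i$ with $F_i\cap G_{i+1}=0$ such that the spaces $U_i=F_i+\dots+F_k$ satisfy
\[\rho(U_2,U_2,U_3,\dots,U_k)\le(JD)^{C'}\delta.\]
\end{lemma}

\begin{proof}
An \emph{$m$-system} consists of $m$ vectors of each \emph{level} $l\in\{2,\dots,k\}$, where the vectors of level $l$ lie in $G_l$ and are independent modulo $G_{l+1}$. A $k$-tuple of its vectors is \emph{allowed} if its $l$th entry has level at least $l$ for every $l$. The system is \emph{$(t,\eta)$-good} if $\rho\le\eta$ on every allowed tuple with more than $t$ distinct entries. Every system is $(k,0)$-good.

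Let $t\ge1$, $e=(km)^k$ and $b=(J+3)e$. We show that a $(t,\eta)$-good $mb$-system yields a $(t-1,\,4b\delta+(2b)^k\eta)$-good $m$-system. Applying this $k$ times gives a $(0,(JD)^{O(1)}\delta)$-good $D$-system. The lemma then follows by subadditivity, with $F_i$ spanned by the vectors of level $i$.

Split each level into $m$ groups of $b$ vectors. For a group $a$, let $Z_a$ be its span, let $v_a$ be the sum of its members, and let $z_a$ be a variable in $Z_a$. Consider an allowed tuple of groups $\mathbf a=(a_1,\dots,a_k)$ with exactly $t$ distinct entries; there are at most $e$ of these. Put $w_l=z_{a_l}$ if $l$ is the first position at which $a_l$ occurs, and $w_l=v_{a_l}$ otherwise. With $R=\lfloor1/(2\delta)\rfloor$, define
\[H_{\mathbf a}(z)=\big(1-\rho(w_1,\dots,w_k)\big)^R.\]
Each variable occupies at most one position, so $H_{\mathbf a}$ is SCP on $\prod_aZ_a$. Given $w_2,\dots,w_k$, the variable $w_1$ lies in the corresponding subspace $W$ with probability at least $2^{-J}$. Hence $\E H_{\mathbf a}\ge2^{-J-1}$, and $\E\prod_{\mathbf a}H_{\mathbf a}\ge2^{-(J+1)e}$ by Observation~\ref{basic}(d).

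The probability that $z_a\in\{0,v_a\}$ for some $a$ is at most $2km2^{-b}\le2^{-(J+1)e-1}$. So we can fix $z_a\in Z_a\setminus\{0,v_a\}$ with $\prod_{\mathbf a}H_{\mathbf a}(z)\ge2^{-b}$. Every factor is at most $1$, so for every $\mathbf a$ we have
\[\rho(w_1,\dots,w_k)\le b/R\le4b\delta.\]

The vectors $z_a$ form an $m$-system. Let $(z_{a_1},\dots,z_{a_k})$ be allowed. If it has more than $t$ distinct entries, then expanding each entry as a sum of old vectors shows that $\rho\le b^k\eta$ on it. If it has exactly $t$, write $z_a=v_a+(v_a+z_a)$ in each position that is not a first occurrence. By subadditivity, $\rho(z_{a_1},\dots,z_{a_k})$ is at most $\rho(w_1,\dots,w_k)$ plus fewer than $2^k$ further terms. Each further term has both $z_a$ and $v_a+z_a$ among its entries, for some $a$, and these are sums of disjoint nonempty sets of old vectors. It therefore expands into allowed tuples with more than $t$ distinct entries, and is at most $b^k\eta$.
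\end{proof}

\subsection{The induction}

We now prove Proposition~\ref{flat}, assuming it for $k-1$ if $k\ge2$. It suffices to find an exponent $C$ that works for all large $P$, since we can then replace $P$ by a fixed power of $P$. Passing to a subflag does not decrease $\E K$, so we may assume that every quotient $G_i/G_{i+1}$ has dimension $n=P^C$. Normalize so that $\E K=1$, and write $\Phi=\Phi_K$. Then $1\le\Phi\le2^P$.

All $o(1)$ terms are uniform as $P\to\infty$. A quantity is \emph{polynomial} if it is at most $P^{O(1)}$, with an exponent that does not depend on $C$. It is \emph{negligible} if it is at most a polynomial times $n2^{-P}$; in particular it is then $o(1)$.

Our goal is to find a chain $U_1\ge\dots\ge U_k$, with $U_i\le G_i$, such that
\begin{itemize}
\item[(i)] the restriction of $K$ to $\prod U_i^{u_i}$ satisfies the hypotheses of Lemma~\ref{local};
\item[(ii)] the image of $U_i$ in $G_i/G_{i+1}$ has dimension at least $2P$ for each $i$.
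\end{itemize}

To see that this is enough, choose $N_i\in U_i^P$ uniformly and independently, and let $V_i=\spn{N_i,\dots,N_k}$. By (ii), this is a subflag of width $P$ with probability $1-o(1)$. Its generic points then have the form $y_i=\sum_{l\ge i}N_lc_{il}$, where the $c_{il}$ are $P\times u_i$ matrices and $c_{ii}$ has rank $u_i$. There are at most $2^{k^2P^2}$ choices of such matrices. For each choice, the point $(y_1,\dots,y_k)$ is uniform on $\prod U_i^{u_i}$, as one sees by revealing $N_k,\dots,N_1$ in turn and using that the $U_i$ are nested. By Lemma~\ref{local} and a union bound, the conclusion of the proposition holds with probability $1-o(1)$, with $\lambda=\frac12\Phi(U_1,\dots,U_k)\ge\frac12$.

To find the $U_i$, put $\theta_i=4P/D_i$, so that $\theta_iD_{i+1}^{19}=o(1)$. Define the \emph{score}
\[\sigma(A_1,\dots,A_k)=\log\Phi(A_1,\dots,A_k)-\theta_1\cdim A_1-\sum_{i\ge2}\theta_i(D_i-\dim A_i),\]
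where the codimension is taken in $G_1$. If $k=1$, let $U_1$ maximize the score. Then \eqref{stable} holds, and $\sigma(U_1)\ge\sigma(G_1)=0$ gives $\cdim U_1\le D_1$. This proves (i) and (ii).

From now on $k\ge2$. We will apply the induction hypothesis twice, obtaining subflags of widths at least $n_1$ and $n_2$. These are sufficiently large polynomial quantities: $n_2$ is chosen first, then $n_1$, and finally $C$.

\medskip
{\bf Step 1: fixing the best possible score}. Put $q=D_1^2$ and $t=\theta_1q=4PD_1$. For a tuple of subspaces $\mathbf A=(A_2,\dots,A_k)$ with $A_i\le G_i$, let $Y(\mathbf A)=\E_{M\in G_1^t}\Phi(M,\mathbf A)^q$. We claim that
\begin{equation}\label{moment}
q^{-1}\log Y(\mathbf A)=\max_{W\le G_1}\big(\log\Phi(W,\mathbf A)-\theta_1\cdim W\big)+o(1).
\end{equation}
Let $\lambda_j$ be the maximum of $\Phi(W,\mathbf A)$ over all $W$ of codimension $j$. Considering $M\in W^t$ shows that $Y(\mathbf A)\ge2^{-tj}\lambda_j^q$, which is one half of \eqref{moment}.

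For the other half, let $g$ be the function on $G_1^{u_1}$ obtained by averaging $K$ over $\prod_{i\ge2}A_i^{u_i}$. A frequency $\xi$ of $g$ is a $u_1$-tuple of linear functionals on $G_1$, and $\Phi(W,\mathbf A)$ is the sum of $\widehat g(\xi)$ over those $\xi$ whose functionals vanish on $W$. Hence
\[Y(\mathbf A)=\sum_{\xi_1,\dots,\xi_q}\widehat g(\xi_1)\cdots\widehat g(\xi_q)\,2^{-t\dim\spn{\xi_1,\dots,\xi_q}},\]
where the span is that of all the functionals involved. If it has dimension $j$, then it is generated by at most $j$ of the $\xi_l$. There are at most $(q+1)^j$ choices for their indices. Summing over their values contributes at most $g(0)^j\le2^{Pj}$, and summing over each remaining $\xi_l$ contributes at most $\lambda_j$. As $2(q+1)\le2^P$, we get
\[Y(\mathbf A)\le\sum_j\big((q+1)2^{P-t}\big)^j\lambda_j^q\le2\max_j2^{-(t-2P)j}\lambda_j^q.\]
Since $1\le\lambda_j\le2^P$, this maximum is attained at some $j\le D_1$. Then $2Pj/q=o(1)$, and \eqref{moment} follows.

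For $N=(N_2,\dots,N_k)\in\prod_{i\ge2}G_i^{D_i}$, define
\[Z(N)=\sum_{B_2,\dots,B_k}2^{-q\sum_{i\ge2}\theta_i(D_i-\dim B_i)}\,Y(N_2B_2,\dots,N_kB_k),\]
where $B_i$ runs over all subspaces of $\F_2^{D_i}$. The number of terms is at most $2^{kD_2^2}=2^{o(q)}$. The function $Z$ is SCP by Observation~\ref{basic}(c), and $1\le Z\le2^{2Pq}$. By induction, $(G_2,\dots,G_k)$ has a subflag $\mathbf G'$ of width at least $n_1$ on whose generic points $Z$ varies by a factor of at most $3$. So by \eqref{moment} there are $\sigma^*\ge0$ and $\gamma=o(1)$ such that every generic point $N$ of $\mathbf G'$ satisfies
\begin{equation}\label{best}
\Big|\max_{W\le G_1,\ A_i\le\spn{N_i}}\sigma(W,\mathbf A)-\sigma^*\Big|\le\gamma.
\end{equation}
Call $\mathbf A$ \emph{admissible} if $A_i\le G_i'$, $A_i\cap G_{i+1}'=0$ and $\dim A_i\le D_i$ for all $i\ge2$. Bases of such spaces extend to a generic point, so
\begin{equation}\label{ceiling}
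\sigma(W,\mathbf A)\le\sigma^*+o(1)\qquad\text{for all admissible $\mathbf A$ and all $W\le G_1$.}
\end{equation}

A maximizer in \eqref{best} has score at least $-\gamma$. As $\log\Phi\le P$, it has $\cdim W\le D_1/2$ and $\dim A_i\ge D_i/2$. At least half of all points of $\prod(G_i')^{D_i}$ are generic. Write $A_i=N_iB_i$, apply the pigeonhole principle to $\cdim W$ and the $B_i$, and restrict each $N_i$ to $B_i$. This gives integers $j\le D_1/2$ and $a_i\in[D_i/2,D_i]$ such that a proportion at least $2^{-D_1}$ of all $N\in\prod_{i\ge2}(G_i')^{a_i}$ are \emph{optimal}. By this we mean that $N$ is generic and that some $W_N\le G_1$ satisfies
\begin{equation}\label{optimal}
\cdim W_N=j,\qquad\sigma(W_N,\spn{N_2},\dots,\spn{N_k})\ge\sigma^*-\gamma.
\end{equation}
Optimality depends only on the spans $\spn{N_i}$, and we choose $W_N$ to depend only on them as well.

\medskip
{\bf Step 2: passing to a function that is often near its maximum}. Put $h=4P$. Choose an optimal $N$ uniformly at random, and then choose $M\in W_N^h$ uniformly. Let $X_1=\spn M$, and for $i\ge2$ let $X_i$ be spanned by the first $h$ entries of $N_i$. Write $\mathbf X=(X_1,\dots,X_k)$. We always have $\Phi(\mathbf X)\ge\Phi(W_N,N)$.

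Condition on the spans $\spn{N_i}$. A random element of $X_i^{u_i}$ is given by a random $h\times u_i$ matrix of coefficients, which has rank $u_i$ with probability at least $1-2^{-3P}$. In that case the element is uniform on $W_N^{u_1}$ if $i=1$, and is uniform among the independent $u_i$-tuples of $\spn{N_i}$ if $i\ge2$. So its law is within $2^{1-3P}$ of uniform in total variation, and the $k$ elements are independent. It follows that $\E\,\Phi(\mathbf X)\le\Phi(W_N,N)+2k2^{-2P}$. Thus, with probability at least $1/2$,
\begin{equation}\label{anchor}
0\le\Phi(\mathbf X)-\Phi(W_N,N)\le2^{-P}.
\end{equation}

A uniform element of $G_1^h$ lies in $W_N^h$ with probability $2^{-jh}$. Put $p=D_1+jh+1$ and $b_i=a_i-h$. By averaging, we can fix $M$ and the first $h$ entries of each $N_i$, and hence fix $\mathbf X$, so that the following holds. For a proportion at least $2^{-p}$ of all choices $N'\in\prod_{i\ge2}(G_i')^{b_i}$ of the remaining entries, $N$ is optimal, $X_1\le W_N$, and \eqref{anchor} holds. Define
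\[L(y)=\Phi(\mathbf X)^{-1}\,\E_{x\in\prod X_i^{u_i}}K(x+y),\qquad\rho=1-\Phi_L.\]
The function $L$ is SCP, so $L\le L(0)=1$ and $\rho$ is monotone and subadditive in each argument. Explicitly,
\[1-\rho(A_1,\dots,A_k)=\Phi(A_1+X_1,\dots,A_k+X_k)/\Phi(\mathbf X).\]
For each $N'$ as above, \eqref{anchor} therefore gives $\rho(W_N,N')\le2^{-P}$.

The same formula shows that $\Phi(A_1,\dots,A_k)\ge(1-\rho(A_1,\dots,A_k))\,\Phi(W_N,N)$ for any one of these $N$. Compare this with \eqref{optimal}, using $\theta_i(h+2D_{i+1})=o(1)$. We find that if $\rho(A_1,\dots,A_k)=o(1)$ and $\dim A_i\ge b_i-2D_{i+1}$ for all $i\ge2$, then
\begin{equation}\label{floor}
\sigma(A_1,\dots,A_k)\ge\sigma^*+\theta_1(j-\cdim A_1)-o(1).
\end{equation}

\medskip
{\bf Step 3: choosing $U_2,\dots,U_k$}. On $\prod_{i\ge2}(G_i')^{b_i}$, consider the SCP function
\[H(N')=\E_{x\in G_1}\big(1-\rho(x,N')\big)^{2^P}.\]
We have $H\le1$, and $H\ge2^{-j-2}$ on a set of density at least $2^{-p}$. So $\E H^p\ge2^{-p(j+3)}$. The exponent $p(j+3)$ has a polynomial bound that does not involve $n_1$. We may therefore apply the induction hypothesis to $H^p$, and obtain a subflag $\mathbf G''$ of $\mathbf G'$, of width at least $n_2$, at whose generic points $H\ge2^{-j-4}$.

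For such a point $N'$, a proportion at least $2^{-j-5}$ of all $x\in G_1$ satisfy $(1-\rho(x,N'))^{2^P}\ge2^{-j-5}$, and hence $\rho(x,N')\le(j+5)2^{-P}$. These $x$ span a subspace of codimension at most $j+5$, and at most $kn$ of them form a basis for it. By subadditivity and monotonicity we conclude:
\begin{itemize}
\item[$(*)$] If $A_i\le G_i''$, $A_i\cap G_{i+1}''=0$ and $\dim A_i\le b_i$ for all $i\ge2$, then there is $W\le G_1$ of codimension at most $j+5$ for which $\rho(W,A_2,\dots,A_k)$ is negligible.
\end{itemize}

Every vector of $G_i''$ is a sum of two vectors of $G_i''\setminus G_{i+1}''$. By intersecting $2^{k-1}$ subspaces given by $(*)$, we see that the flag $(G_1,G_2'',\dots,G_k'')$ satisfies the hypothesis of Lemma~\ref{isotropic}, with $J=2^{k-1}(j+5)$ and a negligible $\delta$. Apply that lemma with $D=D_2$, and shrink the resulting spaces. We get $F_i\le G_i''$ with $F_i\cap G_{i+1}''=0$ and $\dim F_i=b_i$ such that, for $U_i=F_i+\dots+F_k$,
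\begin{equation}\label{iso}
\rho(U_2,U_2,U_3,\dots,U_k)\quad\text{is negligible.}
\end{equation}
Note that $\dim U_i\le2D_i$. Put $U_{k+1}=0$.

\medskip
{\bf Step 4: choosing $U_1$}. We cannot apply $(*)$ to the nested spaces $U_i$ directly, so we write each as a sum of two spaces that almost coincide. For $i\ge2$, choose a decomposition $F_i=E_i\oplus T_i$ with an isomorphism $\phi_i:T_i\to U_{i+1}$, and let
\[F_i'=E_i\oplus\{x+\phi_i(x):x\in T_i\}.\]
Then $F_i+F_i'=U_i$, $F_i'\cap G_{i+1}''=0$, $\dim F_i'=b_i$ and $\dim E_i\ge b_i-2D_{i+1}$. Apply $(*)$ to each of the $2^{k-1}$ choices $A_i\in\{F_i,F_i'\}$, obtaining subspaces $W_\omega$. Let $W^+$ be their sum and $W^-$ their intersection. By monotonicity and subadditivity, both
\[\rho(W^+,E_2,\dots,E_k)\qquad\text{and}\qquad\rho(W^-,U_2,\dots,U_k)\]
are negligible.

The tuple $(E_2,\dots,E_k)$ is admissible, so \eqref{ceiling} and \eqref{floor} give $\cdim W^+\ge j-o(1/\theta_1)$. As $\cdim W_\omega\le j+5$, each $W_\omega$ has codimension $o(1/\theta_1)$ in $W^+$. Hence $\cdim W^-\le j+o(1/\theta_1)$.

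Now set $U_1=W^-+U_2$, so that $U_1\ge U_2\ge\dots\ge U_k$. By \eqref{iso} and subadditivity, $\rho(U_1,\dots,U_k)$ is negligible. So \eqref{floor} gives
\begin{equation}\label{attained}
\sigma(U_1,\dots,U_k)\ge\sigma^*-o(1).
\end{equation}

Property (ii) holds because $\cdim U_1\le D_1$ and $b_i\ge2P$. For (i), it remains to check \eqref{stable}. Let each $U_i'\le U_i$ have codimension at most $D_{i+1}^{19}$. Put $A_1=U_1'$, and $A_i=U_i'\cap F_i$ for $i\ge2$. Then $(A_2,\dots,A_k)$ is admissible, so $\sigma(A_1,\dots,A_k)\le\sigma(U_1,\dots,U_k)+o(1)$ by \eqref{ceiling} and \eqref{attained}. Each $A_i$ has codimension $o(1/\theta_i)$ in $U_i$, and therefore
\[\Phi(U_1',\dots,U_k')\le\Phi(A_1,\dots,A_k)\le(1+o(1))\,\Phi(U_1,\dots,U_k).\]
This proves (i), and completes the proofs of Proposition~\ref{flat} and Theorem~\ref{upper}. \qed

\section{Proof of Theorem~\ref{polys}}\label{sec:polys}

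Assume that $d$ is large in terms of $s$, and put $k=\lfloor d/8\rfloor$. Choose $Q_1,\dots,Q_k$ independently and uniformly among the polynomial functions on $\F_2^n$ that have degree at most $s-1$ and vanish at $0$. Color $x$ blue if $Q_l(x)=0$ for at most $2^{-s}k$ indices $l$, and red otherwise.

If there were a blue $s$-dimensional subspace, then some $Q_l$ would equal $1$ at all of its $2^s-1$ nonzero vectors. This is impossible, since a polynomial of degree less than $s$ sums to zero over such a subspace.

To exclude red subspaces, put $m=\lfloor d/4\rfloor-2$ and $M=\binom m{s-1}$, and let $Q$ be one of our random polynomials. We claim that every set $X$ of at least $2^{d/2-1}$ nonzero vectors satisfies
\begin{equation}\label{fewones}
\P\big(|\{x\in X:Q(x)=1\}|<|X|/16\big)\le2e^{-M/8}.
\end{equation}
Let $Y\subset X$ have size at least $|X|/2>4^m$. The images of the elements of $Y$ under a random linear map $\pi:\F_2^n\to\F_2^m$ are uniform and pairwise independent. By Chebyshev's inequality, a given point is missed with probability at most $2^m/|Y|<2^{-m}$. So some $\pi$ maps $Y$ onto $\F_2^m$. Choose one preimage in $Y$ of each vector of weight $s-1$. The multilinear monomials of degree $s-1$, composed with $\pi$, show that the values of $Q$ at these $M$ points are independent uniform bits.

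We can therefore cover at least half of $X$ by disjoint sets of $M$ points with this property. By Hoeffding's inequality, each such set has fewer than $M/4$ ones with probability at most $e^{-M/8}$. By Markov's inequality, the probability that at least half of the sets do so is at most $2e^{-M/8}$. This gives \eqref{fewones}.

Now fix a $d$-dimensional subspace $V$. Start with $X=V\setminus\{0\}$, and reveal the $Q_l$ in turn. If $Q_l=1$ on at least $1/16$ of $X$, replace $X$ by that part; otherwise keep $X$ and record a failure. We have $|X|\ge2^{d-1-4k}\ge2^{d/2-1}$ throughout. If there are at most $2^{-s}k$ failures, then every vector of the final set $X$ is blue. Hence
\[\P(V\text{ is red})\le2^k\big(2e^{-M/8}\big)^{2^{-s}k}\le2^{-c_s'd^s}\]
for some $c_s'>0$. There are at most $2^{nd}$ choices of $V$, so for $n<c_s'd^{s-1}$ some outcome has no red $d$-dimensional subspace. \qed

\section{Concluding remarks and open problems}

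Following \cite{HP}, let $f(n,\alpha)$ be the largest $d$ such that $A+A$ contains a $d$-dimensional subspace for every $A\subset\F_2^n$ of density at least $\alpha$. Hunter and Pohoata asked whether $f(Cd,2^{-d})\ge d$ for some absolute constant $C$. The answer is no. The set $S$ of Section~\ref{sec:lower} meets every $d$-dimensional subspace, so it has density at least $2^{-d}$, and it is disjoint from $S+S$. Hence $f(n,2^{-d})<d$ for some $n\gg d^{3/2}/\log^3d$.

The exponent $3/2$ comes from using about $d$ blocks, each of which contributes a codimension of about $\sqrt d$. Green \cite{Green} has asked whether this square root is the worst possible behavior for a set of constant density. This suggests the following question.

\begin{question}
Is $R_{\F_2}(2,d)=d^{3/2+o(1)}$?
\end{question}

The exponent $C_s$ given by our proof of Theorem~\ref{upper} grows very quickly, since the induction hypothesis is used twice at each step. It is far from the exponent $s-1$ of Theorem~\ref{polys}.

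\begin{question}
Can one take $C_s=O(s)$ in Theorem~\ref{upper}, for large $d$?
\end{question}

Iterating Theorem~\ref{upper} shows that the multicolor number $R_{\F_2}(s_1,\dots,s_r,d)$ is polynomial in $d$ for all fixed $s_1,\dots,s_r$. It would be interesting to obtain polynomial dependence on $r$ as well, as was done in \cite{HP} when all $s_i=2$. Finally, our upper bound uses the fact that parallelepipeds over $\F_2$ are affine subspaces. It therefore does not address the question from \cite{HP} of whether $R_{\F_3}(2,d)$ is polynomial in $d$.

\begin{thebibliography}{99}

\bibitem{BBC} P. Balister, B. Bollob\'as, M. Campos, S. Griffiths, E. Hurley, R. Morris, J. Sahasrabudhe and M. Tiba, Upper bounds for multicolour Ramsey numbers, arXiv:2410.17197.

\bibitem{BRS} R. Beigel, N. Reingold and D. Spielman, PP is closed under intersection, \emph{J. Comput. System Sci.} 50 (1995).

\bibitem{BK} A. Bishnoi and G. Kucheriya, Multicolor vector space Ramsey numbers over the binary field, arXiv:2607.17263.

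\bibitem{BS} T. F. Bloom and O. Sisask, The Kelley--Meka bounds for sets free of three-term arithmetic progressions, \emph{Essential Number Theory} 2 (2023).

\bibitem{Brauer} R. Brauer, A note on systems of homogeneous algebraic equations, \emph{Bull. Amer. Math. Soc.} 51 (1945).

\bibitem{CS} E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{FY} B. Frederickson and L. Yepremyan, Vector space Ramsey numbers and weakly Sidorenko affine configurations, \emph{Q. J. Math.} 76 (2025).

\bibitem{GN} J. Geelen and P. Nelson, The critical number of dense triangle-free binary matroids, arXiv:1406.2588.

\bibitem{GLR} R. L. Graham, K. Leeb and B. L. Rothschild, Ramsey's theorem for a class of categories, \emph{Adv. Math.} 8 (1972).

\bibitem{Green} B. Green, Finite field models in additive combinatorics, in \emph{Surveys in Combinatorics 2005}, Cambridge University Press.

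\bibitem{HKL} K. Hosseini, Z. Kelley and S. Lovett, Improvements and barriers on the Bogolyubov--Ruzsa theorem, arXiv:2612.03344.

\bibitem{HP} Z. Hunter and C. Pohoata, On off-diagonal Ramsey numbers for vector spaces over $\F_2$, \emph{Math. Proc. Cambridge Philos. Soc.} 179 (2025); arXiv:2309.02424.

\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, \emph{Proc. 64th IEEE Symposium on Foundations of Computer Science} (2023).

\bibitem{Kriz} I. K\v r\'\i\v z, Large independent sets in shift-invariant graphs, \emph{Graphs Combin.} 3 (1987).

\bibitem{NT} I. Narang and Y. Tang, Schrijver number quasi-tensorization and multicolor Ramsey bounds via robust OR polynomials, arXiv:2607.25023.

\bibitem{NN} P. Nelson and K. Nomoto, The structure of claw-free binary matroids, \emph{J. Combin. Theory Ser. B} 150 (2021).

\bibitem{Newman} D. J. Newman, Rational approximation to $|x|$, \emph{Michigan Math. J.} 11 (1964).

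\bibitem{Ruzsa} I. Z. Ruzsa, Arithmetic progressions in sumsets, \emph{Acta Arith.} 60 (1991).

\bibitem{Sanders} T. Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE} 5 (2012).

\bibitem{SS} T. Schoen and O. Sisask, Roth's theorem for four variables and additive structures in sums of sparse sets, \emph{Forum Math. Sigma} 4 (2016).

\bibitem{YM} G. Yang and Y. Mao, Multicolour Ramsey numbers and a conjecture of Morris, arXiv:2608.01962.

\end{thebibliography}

\end{document}
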